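\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\calF}{\mathcal F}
\newcommand{\calD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Unique continuation through bubbling]{Unique continuation through bubbling for the harmonic map heat flow into the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic map heat flow from a closed surface or $\R^2$ to $\Sp$, with no symmetry and no restriction on the energy or on the bubbles. We prove strong unique continuation at singular times. At every point, including the blow-up points, the radiation of a nonconstant solution differs from its value there to a finite integer order $m$, and its tangent maps are nonzero homogeneous polynomials. In particular, the flow cannot become constant in finite time by shedding bubbles. The same integer controls the blow-up: all bubbles at the point lie in a ball of radius $O((T-t)^{(m+1)/2})$. The proof uses a frequency function that remains almost monotone across arbitrary bubble trees. This monotonicity comes from a scale-invariant approximate Euler identity for the Dirichlet energy modulo $4\pi\bbZ$.
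\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(\Sigma,g)$ be a closed connected Riemannian surface or the Euclidean plane. We study the harmonic map heat flow
\begin{equation}\tag{HMHF}\label{HMHF}
u_t=\tau(u)\coloneqq\Delta u+|\na u|^2u,\qquad u:[0,T_+)\times\Sigma\to\Sp\subset\R^3,
\end{equation}
for arbitrary data of finite energy.

Our main result, Theorem~\ref{thm:main}, concerns the map that remains at a singular time once the bubbles have separated. It shows that this map has a \emph{finite integer order} at each point, and that this order bounds the size of the whole bubble tree at that point.

\subsection{The radiation at a singular time}

The flow was introduced by Eells and Sampson \cite{ES} as the $L^2$-gradient flow of $E(u)=\frac12\int_\Sigma|\na u|^2$. Struwe \cite{St85} constructed global weak solutions that are smooth away from finitely many points of spacetime. Chang, Ding, and Ye \cite{CDY} showed that singular points occur. At a singular time $T$ the solution splits into concentrating harmonic spheres, the bubbles, and a limit $u^*=u(T)$, called the radiation or the body map. This decomposition holds along suitable sequences of times \cite{Qing,DT}. For maps from $\R^2$ to $\Sp$, Jendrej, Lawrie, and Schlag \cite{JLS} proved that every sequence of times has a subsequence along which it holds.

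More is known under symmetry. Jendrej and Lawrie \cite{JL} proved soliton resolution in the equivariant classes. In the $1$-equivariant class there is only one bubble, by van der Hout \cite{Hout} on the disk and by Kim \cite{Kim} on the plane. Kim then raises the problem of how the scale of this bubble depends on the radiation.

The decompositions above say only that $u^*$ has finite energy. They allow $u^*$ to be flat at the singular point. On a closed surface they even allow all the energy to disappear into the bubbles, so that the flow becomes constant in finite time. For smooth solutions, unique continuation and backward uniqueness exclude both scenarios. At a singular point the classical arguments do not apply, because the coefficient $|\na u|^2$ in \eqref{HMHF} concentrates into a Dirac mass, possibly on many scales at once. We show that their conclusions remain true.

\begin{thm}[Finite order of the radiation]\label{thm:main}
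Let $u$ be the solution of \eqref{HMHF} with a nonconstant datum of finite energy. Let $T\in(0,T_+]$ be finite and let $u^*=u(T)$. Fix $x_0\in\Sigma$ and write $r=\dist(\cdot,x_0)$. Then $u^*$ extends continuously to $x_0$, with a value $p\in\Sp$, and there is an integer $m\geq1$ with the following properties.

\emph{(Order)} The function $h(R)\coloneqq\max_{r=R}|u^*-p|$ satisfies
\begin{equation}\label{eq:order}
h(R)\les R^m\quad\text{and}\quad\frac{\log h(R)}{\log R}\to m\quad\text{as}\quad R\to0.
\end{equation}

\emph{(Tangent maps)} Every sequence $R_j\to0$ has a subsequence along which
\begin{equation}\label{eq:tangent}
\frac{u(T+R_j^2\sigma,\exp_{x_0}(R_jy))-p}{h(R_j)}\to P(\sigma,y)
\end{equation}
in $C^\infty_{\mathrm{loc}}((-\infty,0]\times(\R^2\setminus\{0\}))$. Here $P$ is a nonzero $T_p\Sp$-valued polynomial satisfying $P_\sigma=\Delta P$ and $P(\lambda^2\sigma,\lambda y)=\lambda^mP(\sigma,y)$.

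\emph{(Size of the bubbles)} As $t\to T$,
\begin{equation}\label{eq:size}
\int_{r\leq\sqrt{T-t}}r^2|\na u(t)|^2\les(T-t)^{m+1}.
\end{equation}
\end{thm}

By \eqref{eq:size}, the scale of every bubble at $x_0$ and its distance to $x_0$ are $O((T-t)^{(m+1)/2})$. Applying the theorem between consecutive singular times gives the following.

\begin{cor}[Strong unique continuation]\label{cor:uc}
Let $u$ be Struwe's global weak solution of \eqref{HMHF}. Suppose that for some $t>0$ and $p\in\Sp$, the map $u(t)-p$ vanishes to infinite order at one point, regular or singular. Then the initial datum is constant. In particular, a nonconstant solution never becomes constant.
\end{cor}

The method also applies at infinite time.

\begin{thm}[Global solutions on the plane]\label{thm:global}
Let $\Sigma=\R^2$, $T_+=\infty$, and $u(0)-p\in H^1(\R^2)$ for some $p\in\Sp$. Then $\|u(t)-p\|_{L^2}$ has a finite limit as $t\to\infty$, and $E(u(t))=4\pi k+o(1/t)$ for some integer $k$.
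\end{thm}

A bubble of scale $\lambda$ contributes at least a multiple of $\lambda^2$ to $\|u-p\|_{L^2}^2$. Hence for such data the scales in the decomposition of \cite{JLS} are bounded, rather than only $o(\sqrt t)$. Some decay of the datum is necessary, as the growing scales constructed in \cite{WZZ} show.

\subsection{An approximate Euler identity}

For a map $u:\R^2\to\Sp$ with $u-p\in H^2$, integration by parts gives
\begin{equation}\label{eq:ibp}
2E(u)+\int\tau(u)\cdot(u-p)=\int|\na u|^2(1-u\cdot p).
\end{equation}
If $E$ were a quadratic form in $u-p$, the left side would vanish by Euler's identity. Our theorems rest on the fact that it nearly vanishes modulo $8\pi\bbZ$.

\begin{prop}[Approximate Euler identity]\label{prop:euler}
For every $E_0>0$ there are $\gamma\in(0,1]$ and $C>0$ such that every $u:\R^2\to\Sp$ with $u-p\in H^2(\R^2)$ and $E(u)\leq E_0$ satisfies
\[
\dist\Big(\int_{\R^2}|\na u|^2(1-u\cdot p)\,dx,\ 8\pi\bbZ\Big)\leq C\big(\|\tau(u)\|_{L^2}\|u-p\|_{L^2}\big)^{1+\gamma}.
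\]
\end{prop}

\subsection{Discussions on the results}

\begin{rem}[Method and novelties]
We use the Dirichlet quotient argument for backward uniqueness \cite{BT} and its Gaussian version, Poon's frequency function \cite{Poon}. The numerator of the frequency is the excess of Struwe's monotone quantity \cite{St88} over its quantized limit. The new ingredient is Proposition~\ref{prop:euler}, which makes this quotient almost monotone. No bubble is modulated, and the bubble decomposition is not used.
\end{rem}

\begin{rem}[Unique continuation]
For parabolic inequalities with bounded coefficients, space-like unique continuation and backward uniqueness are classical; see \cite{EF}. On the plane, a constant radiation can also be excluded with the exterior backward uniqueness theorem of \cite{ESS}. That argument is not available on a closed surface, and it gives no information on the order at a singular point. We know of no earlier lower bound for the radiation at a general singular point.
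\end{rem}

\begin{rem}[Regularity of the radiation]
Topping \cite{TopW} constructed a smooth target for which $u^*$ is discontinuous, and conjectured continuity for analytic targets. Continuity was proved for almost holomorphic flows by Song and Waldron \cite{SW}, whose setting is studied further in \cite{HLS}. It was also proved under a polynomial improvement of the self-similar rate by Waldron \cite{WalII}, and for isolated bubbles by Rupflin, Waldron, and Woodward \cite{RWW}. The upper bound in \eqref{eq:order} covers all singularities for the target $\Sp$. Our main concern is the opposite bound.
\end{rem}

\begin{rem}[Blow-up rates]
In the $1$-equivariant class, Angenent, Hulshof, and Matano \cite{AHM} proved that the scale is $o(T-t)$. The rates $(T-t)^L|\log(T-t)|^{-2L/(2L-1)}$, $L\in\mathbb N$, were predicted in \cite{BHK} and constructed by Rapha\"el and Schweyer \cite{RS1,RS2}. See \cite{DDW} for $L=1$ without symmetry. For these solutions \eqref{eq:size} forces $m\leq2L-1$. The case $L=1$ shows that the exponent in \eqref{eq:size} cannot be improved for $m=1$. Theorem~\ref{thm:main} bounds the scale only from above. It does not count the bubbles, and it does not assert that $P$ is unique.
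\end{rem}

\begin{rem}[\L ojasiewicz inequalities]
The closest precedents of Proposition~\ref{prop:euler} are Topping's quantization estimate \cite{TopA} and Waldron's inequality $\dist(E(u),4\pi\bbZ)\les\|\tau(u)\|_{L^2}^\alpha$ for maps $\Sp\to\Sp$ \cite{WalL}. The latter holds with $\alpha=1$ in general, and with $\alpha>1$ unless $u$ is nearly constant on an open set. Nearly constant maps are exactly the case needed here. From \cite{TopA} we take the use of the Hopf differential. From \cite{WalL} we take the idea that lower bounds on the energy density improve the exponent. We obtain such bounds from a BMO estimate for $\log(1+|\na u|^2)$, in the spirit of the logarithmic Bochner formulas of \cite{SY} and the exponential integrability of \cite{BM}.
\end{rem}

\subsection{Statements of the regularity theory}

We use the following standard facts; see \cite{St85,LW,SW}, and \cite{JLS} for the plane.

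\begin{prop}[Struwe]\label{prop:struwe}
A datum of finite energy generates a unique maximal solution. It is smooth for $0<t<T_+$, has bounded gradient on compact subintervals of $(0,T_+)$, and satisfies $\frac{d}{dt}E(u)=-\|u_t\|_{L^2}^2$.

\emph{(Small energy)} There are $\eps_0,R_0>0$ with the following property. Let $R\leq R_0$ and $R^2<t_1<T_+$. If the energy of $u(t)$ on $B_R(x_1)$ is at most $\eps_1\leq\eps_0$ for all $t\in[t_1-R^2,t_1]$, then $R|\na u|+R^2|\na^2u|\les\eps_1^{1/2}$ at $(t_1,x_1)$.

\emph{(Finite time)} If $T\leq T_+$ is finite, there is a finite set $S$ such that $u$ extends smoothly to $\{T\}\times(\Sigma\setminus S)$. Outside any neighborhood of $S$, the gradient is bounded for $t\in[T/2,T]$.
\end{prop}

Struwe's weak solution is obtained by restarting the flow from $u(T_+)$.

\subsection{Strategy of the proof}

Suppose first that $u^*\equiv p$. Let $4\pi k$ be the energy lost at time $T$, and put
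\[
\calF=E(u)-4\pi k,\qquad H=\|u-p\|_{L^2}^2,\qquad \theta=\|u_t\|_{L^2},\qquad D=-\tfrac12H'.
\]
The frequency $N=2\calF/H$ satisfies $(\log N)'=-\theta^2/\calF+2D/H$. For the linear heat equation $D=2\calF$, and the Cauchy--Schwarz inequality $D\leq\theta H^{1/2}$ gives $N'\leq0$. For \eqref{HMHF}, the difference $2\calF-D$ is the quantity in Proposition~\ref{prop:euler}. The gain $\gamma$ turns it into an error $\theta^2\calF^{\gamma-1}$ in $(\log N)'$, which is the derivative of a bounded function. Thus $N$ is bounded, and $H$ cannot vanish in finite time.

For the local statement we insert a Gaussian weight centered at $(T,x_0)$. Then either $u^*$ is constant near $x_0$, or the frequency converges. In the second case the normalized solution becomes self-similar. The conservation laws for rotations of the target and dilations of the domain show that the bubbles leave no singularity in the limit. The limit is therefore a polynomial, and the limiting frequency is $m/2$. This is carried out in Section~\ref{sec:freq}. Proposition~\ref{prop:euler} is proved in Section~\ref{sec:euler}, independently of the rest.

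\section{Notation and preliminaries}

\subsection{Notation}
\begin{itemize}
\item $A\les B$ means $|A|\leq CB$. In Section~\ref{sec:euler}, $C$ depends only on $E_0$. Elsewhere it may depend on $\Sigma$, on the solution, and on $x_0$, and further dependence is shown by subscripts. The letter $c$ denotes a small positive constant that may decrease from line to line.
\item $B_R=B_R(x_0)$ is a geodesic ball, $E(u;U)$ is the energy on $U$, and $\na_Yu=du(Y)$.
\item For $p\in\Sp$ we put $\rho=1-u\cdot p=\frac12|u-p|^2$. Along the flow,
\begin{equation}\label{eq:rho}
(\partial_t-\Delta)\rho=-|\na u|^2\,u\cdot p.
\end{equation}
\item $\mathcal S=du\otimes du-\frac12|\na u|^2g$ is the stress-energy tensor. It is trace-free.
\item $\eta$ is a fixed smooth cut-off with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$.
\end{itemize}

\subsection{Preliminary estimates}

We record three elementary facts. For a smooth function $K$ and a compactly supported vector field $Y$, integration by parts gives
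\begin{equation}\label{eq:stress}
\int\dv(K\na u)\cdot\na_Yu=-\int K\langle\na Y,\mathcal S\rangle+\frac12\int|\na u|^2\,Y(K).
\end{equation}
For small $R$, the Hardy inequality $\|v\|_{L^2(\R^2)}\leq\|x\cdot\na v\|_{L^2(\R^2)}$ and a cut-off give
\begin{equation}\label{eq:hardy}
\int_{B_{8R}}|v|^2\les\int_{B_{8R}}r^2|\na v|^2+\int_{B_{8R}\setminus B_R}|v|^2.
\end{equation}
If $\phi$ is Lipschitz and constant outside a compact set, then along the flow
\begin{equation}\label{eq:locen}
\frac d{dt}\int e^\phi|\na u|^2=-2\int e^\phi u_t\cdot(u_t+\na_{\na\phi}u)\leq\frac12\|\na\phi\|_{L^\infty}^2\int e^\phi|\na u|^2.
\end{equation}

\begin{lem}[Localized Euler identity]\label{lem:local}
Fix $x_0\in\Sigma$ and $E_0,C_0>0$. There are $R_1,\mathfrak q_0>0$ and $\gamma\in(0,1]$ with the following property. Let $R\leq R_1$, and let $u:B_{8R}\to\Sp$ be smooth, with energy at most $E_0$ and $R|\na u|\leq C_0$ on $B_{8R}\setminus B_R$. Suppose that
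\[
\mathfrak q\coloneqq\|u-p\|_{L^2(B_{8R})}\big(\|\tau(u)\|_{L^2(B_{8R})}+R^{-2}\|u-p\|_{L^2(B_{8R})}\big)\leq\mathfrak q_0.
\]
Then there is an integer $k$ such that
\[
|E(u;B_{2R})-4\pi k|\les\mathfrak q,\qquad\Big|\int_{B_{2R}}|\na u|^2\rho-8\pi k\Big|\les\mathfrak q^{1+\gamma}.
\]
\end{lem}

\begin{proof}
Rescale to $R=1$ and let $A=B_5\setminus B_2$. On $B_8\setminus B_1$ we have $|\Delta u|\leq|\tau(u)|+C_0|\na u|$. Interior estimates bound $\|u-p\|_{H^2(A)}$ by a multiple of the second factor in $\mathfrak q$. By interpolation,
\[
\|u-p\|_{L^\infty(A)}^2+\|u-p\|_{H^1(A)}^2\les\mathfrak q.
\]
Let $w$ be the radial projection to $\Sp$ of $p+\eta(r/2)(u-p)$. Transport $w$ to the plane by isothermal coordinates, and extend it by $p$. This preserves the two integrals in question and changes $L^2$ norms by bounded factors. We have $\|\tau(w)\|_{L^2}\|w-p\|_{L^2}\les\mathfrak q$. The annulus $A$ contributes $O(\mathfrak q)$ to $E(w)$ and $O(\mathfrak q^2)$ to $\int|\na w|^2(1-w\cdot p)$. Now apply Proposition~\ref{prop:euler} and \eqref{eq:ibp} to $w$.
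\end{proof}

\section{Frequency analysis}\label{sec:freq}

In this section we prove Theorems~\ref{thm:main} and \ref{thm:global}, assuming Proposition~\ref{prop:euler}.

\subsection{The unweighted frequency}

In this subsection a prime denotes $d/dt$, and
\[
\theta=\|u_t\|_{L^2},\qquad H=\|u-p\|_{L^2}^2,\qquad D=-\tfrac12H',\qquad X=\theta H^{1/2}.
\]
Whenever $H$ is finite, we have $|D|\leq X$ and, as in \eqref{eq:ibp}, $2E(u)-D=\int|\na u|^2\rho$.

\begin{prop}[No extinction]\label{prop:ext}
If $T\leq T_+$ is finite and $u(T)\equiv p$, then $u\equiv p$.
\end{prop}

\begin{proof}
Let $E_T=\lim_{t\to T}E(u(t))$ and $\calF=E(u)-E_T=\int_t^T\theta^2$. Since $u(t)-p=-\int_t^Tu_t$, we have
\begin{equation}\label{eq:HF}
H\leq(T-t)\calF.
\end{equation}
Suppose that $H(t_0)>0$ for some $t_0\in(0,T)$. Replacing $T$ by the first zero of $H$ after $t_0$, we may assume that $H$ and $\calF$ are positive on $[t_0,T)$.

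Apply Lemma~\ref{lem:local} at each point of $S$ with a fixed small radius. Outside the corresponding balls $\na u$ is bounded, so this region contributes $O(H)$ to $\int|\na u|^2\rho$. Hence, for $t$ near $T$ and $X$ small,
\[
\dist(2E(u)-D,8\pi\bbZ)\les X^{1+\gamma}+H.
\]
By \eqref{eq:HF} and the integrability of $\theta^2$, we have $\liminf_{t\to T}X=0$. Thus $E_T\in4\pi\bbZ$, and
\begin{equation}\label{eq:eulerflow}
|2\calF-D|\les X^{1+\gamma}+H
\end{equation}
for $t$ near $T$ and $X$ small. If $X$ is not small, \eqref{eq:eulerflow} is trivial.

For $N=2\calF/H$ we have
\[
(\log N)'=-\frac{\theta^2}{\calF}+\frac{2D}H\leq\frac X{\calF H}(2\calF-X).
\]
The right side is nonpositive if $X\geq2\calF$. If $X<2\calF$, then \eqref{eq:eulerflow} gives $2\calF-X\leq2\calF-D\leq C(X\calF^\gamma+H)$. In both cases
\[
(\log N)'\leq C(\theta^2\calF^{\gamma-1}+1).
\]
The right side is integrable up to $T$, because $\theta^2=-\calF'$. So $\calF\les H$ near $T$, which contradicts \eqref{eq:HF}.
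\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $E_\infty=\lim_{t\to\infty}E(u(t))$ and $\calF=E(u)-E_\infty$. From $|(H^{1/2})'|\leq\theta$ and $\theta\in L^2(0,\infty)$ we get $H=o(t)$ and $\liminf_{t\to\infty}X=0$. Moreover, $u(t)-p\in H^2$ for almost every $t$. As above, Proposition~\ref{prop:euler} gives $E_\infty\in4\pi\bbZ$ and $|2\calF-D|\les X^{1+\gamma}$ for large $t$. In particular $\calF\les X$.

If $\calF$ vanishes at some time, then $u$ is stationary afterwards and we are done. Otherwise
\[
H'+4\calF\leq CX^{1+\gamma}\leq C\theta^2\calF^{\gamma-1}H.
\]
Since $\theta^2\calF^{\gamma-1}$ is integrable, $H$ converges and $\int^\infty\calF\,dt<\infty$. As $\calF$ is nonincreasing, $t\calF\to0$.
\end{proof}

\subsection{Gaussian quantities}

Fix a finite $T\leq T_+$ and $x_0\in\Sigma$. From now on
\[
\delta=T-t,\qquad s=-\log\delta,
\]
and a prime denotes $d/ds=\delta\partial_t$. All statements are for large $s$.

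Choose $r_0$ small, so that $B_{4r_0}$ is a normal coordinate ball containing no point of $S$ other than possibly $x_0$. In normal coordinates put
\[
\Psi=(\det g)^{-1/4},\qquad K=\Psi e^{-r^2/4\delta},\qquad G=\eta(r/r_0)^2K,\qquad\xi=r\na r.
\]
Then $\na\xi=g+O(r^2)$ and $\na\log K=-\xi/(2\delta)+O(r)$, and $G\leq1$ for small $\delta$. The function $K/\delta$ is the usual heat parametrix, so
\begin{equation}\label{eq:param}
(\partial_t+\Delta)(K/\delta)=(\Delta\Psi/\Psi)\,K/\delta.
\end{equation}
Let $Z=u_t+\na_{\na\log K}u$. Then $Z\cdot u=0$, $KZ=\dv(K\na u)+K|\na u|^2u$, and
\begin{equation}\label{eq:tauZ}
\delta\tau(u)=\delta Z+\tfrac12\na_\xi u+O(\delta r|\na u|).
\end{equation}
For $p\in\Sp$, we now redefine
\begin{gather*}
F=\frac12\int|\na u|^2G,\qquad\theta^2=\delta\int|Z|^2G,\qquad M=\frac1\delta\int r^2|\na u|^2G,\\
H=\frac1\delta\int|u-p|^2G,\qquad D=-\int(u-p)\cdot Z\,G,\qquad X=\theta H^{1/2}.
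\end{gather*}
Again $|D|\leq X$. Finally, put $\eps=\exp(-c_0e^s)$ with $c_0=r_0^2/16$. Since $u$ is smooth up to time $T$ on $B_{2r_0}\setminus B_{r_0}$, every term below in which a derivative falls on the cut-off is $O(\eps^2)$.

\begin{lem}[Gaussian identities]\label{lem:gauss}
We have
\begin{gather}
M\les\theta^2+\eps^2,\qquad F'=-\theta^2+O(\delta\theta^2+\eps^2),\label{eq:F}\\
H'=-2D+O(\delta H+\eps^2),\qquad2F-D=\int|\na u|^2\rho\,G+O(\eps^2).\label{eq:H}
\end{gather}
\end{lem}

\begin{proof}
Apply \eqref{eq:stress} with $Y=\eta(r/r_0)^2\xi$. Since $\mathcal S$ is trace-free,
\[
\int Z\cdot\na_\xi u\,G=-\tfrac14M+O(\delta M+\eps^2).
\]
The left side is at most $\theta M^{1/2}$ in absolute value, which proves the bound on $M$. Next, by \eqref{eq:tauZ},
\begin{align*}
F'&=-\delta\int u_t\cdot Z\,G-\tfrac18M+O(\eps^2)\\
&=-\theta^2-\tfrac12\int Z\cdot\na_\xi u\,G-\tfrac18M+O(\delta\theta M^{1/2}+\eps^2),
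\end{align*}
and \eqref{eq:F} follows. Finally,
\[
D=\int p\cdot Z\,G=\int|\na u|^2(u\cdot p)\,G+O(\eps^2).
\]
This is the second identity in \eqref{eq:H}. The first follows from \eqref{eq:rho} and \eqref{eq:param}.
\end{proof}

For $a\in(0,1]$, let $\calD_a$ be the set of $(t,x)$ with $T/2\leq t\leq T$, $0<r\leq2r_0$, and $r\geq a\sqrt\delta$.

\begin{lem}[First decay estimates]\label{lem:decay}
There are $k\in\bbZ$, $p\in\Sp$, and $\alpha\in(0,1)$ such that, for every $a\in(0,1]$,
\begin{equation}\label{eq:holder}
|u-p|+r|\na u|\les_ar^\alpha\quad\text{on }\calD_a.
\end{equation}
For this $p$, the function $\calF\coloneqq F-4\pi k+\eps$ is positive and satisfies
\begin{gather}
\calF'\leq-(1-C\delta)\theta^2-\eps,\qquad\calF+H\les\delta^c,\label{eq:calF}\\
2\calF\leq D+C(X^{1+\gamma}+\delta^cH+\eps).\label{eq:key}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{eq:F}, $(F+\eps)'\leq-(1-C\delta)\theta^2-\eps$. So $F$ has a limit $F_\infty$, and $\calF\coloneqq F-F_\infty+\eps$ decreases to zero. Moreover, $\int_s^\infty(\theta^2+M)\les\calF(s)$.

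\textbf{Step 1. A pointwise estimate.} Let $(t_1,x_1)\in\calD_a$ with $t_1<T$ and $R=r(x_1)$ small, and let $A\geq1$. Put $s_R=-\log((a^{-2}+2)R^2)$. On the interval $[t_1-2R^2/A,\,t_1-R^2/A]$ we have $R^2/A\leq\delta\leq e^{-s_R}$. So this interval contains a time $t_0$ with $M\les_aA\calF(s_R)$. At that time, $G\gtrsim e^{-9A/16}$ and $r^2/\delta\gtrsim_a1$ on $B_{R/2}(x_1)$. Hence
\[
E(u(t_0);B_{R/2}(x_1))\les_ae^{3A/4}\calF(s_R).
\]
Apply \eqref{eq:locen} with $\phi=-\frac A{8R}\min\{(\dist(\cdot,x_1)-\frac R4)_+,\frac R4\}$. The growth factor on $[t_0,t_1]$ is at most $e^{A/64}$, and $e^\phi=e^{-A/32}$ outside $B_{R/2}(x_1)$. Thus, for $t\in[t_0,t_1]$,
\[
E(u(t);B_{R/4}(x_1))\les_ae^A\calF(s_R)+e^{-A/64}.
\]
If the right side is small, Proposition~\ref{prop:struwe} at the scale $R/(4\sqrt A)$ gives
\begin{equation}\label{eq:ptwise}
r|\na u|+r^2|\na^2u|\les_aA\big(e^A\calF(s_R)+e^{-A/64}\big)^{1/2}\quad\text{at }(t_1,x_1).
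\end{equation}
Taking $A$ large and fixed, we see that $r|\na u|$ is bounded on $\calD_1$.

\textbf{Step 2. Decay of $\calF$.} Let $R=\sqrt\delta$. By the Poincar\'e inequality on $B_{8R}\setminus B_R$ and \eqref{eq:hardy}, there is $q=q(s)\in\Sp$ with $\|u-q\|_{L^2(B_{8R})}^2\les\delta M$. By \eqref{eq:tauZ} and \eqref{eq:F},
\begin{equation}\label{eq:tauloc}
\delta\|\tau(u)\|_{L^2(B_{8R})}^2\les\theta^2+\eps^2.
\end{equation}
So in Lemma~\ref{lem:local}, applied with $q$ in place of $p$, we have $\mathfrak q\les\theta^2+\eps^2$. Also
\begin{equation}\label{eq:FE}
|F-E(u;B_{2R})|\les M.
\end{equation}
Hence $\dist(F,4\pi\bbZ)\les\theta^2+\eps^2$; this is trivial when $\theta$ is not small. Since $\theta^2$ is integrable, $F_\infty=4\pi k$ for an integer $k$. It follows that $\calF\les\theta^2+\eps\les-\calF'$, and so $\calF\les\delta^c$.

\textbf{Step 3. The point $p$.} Take $A=c\log(1/R)$ in \eqref{eq:ptwise}. This gives $r|\na u|+r^2|\na^2u|\les_ar^\alpha$ on $\calD_a$, for some $\alpha$ independent of $a$. Then $u^*$ has a limit $p$ at $x_0$, and $|u^*-p|\les r^\alpha$. Since $|u_t|\les_ar^{\alpha-2}$ on $\calD_a$, \eqref{eq:holder} follows.

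Splitting the integral at $r=a\sqrt\delta$, we get $M\leq Ca^2+C_a\delta^\alpha$. Thus $M\to0$. By \eqref{eq:hardy} and \eqref{eq:holder}, $H\les M+\delta^\alpha$. By \eqref{eq:H}, $|H'|\les\theta^2+H+\eps$. Therefore $H(s)\les\int_{s-1}^s(\theta^2+H+\eps)\les\delta^c$.

\textbf{Step 4. Proof of \eqref{eq:key}.} We may assume that $X$ is small, since $|D|\leq X$. Apply Lemma~\ref{lem:local} with $R=\sqrt\delta$ and the point $p$. By \eqref{eq:tauloc}, $\mathfrak q\les X+H+\eps$. By \eqref{eq:FE} and $M\to0$, the integer in that lemma is $k$. Outside $B_{2R}$ we have $|\na u|^2\les\delta^{\alpha-1}$ on the support of $G$. Since $G\leq1$,
\[
\int|\na u|^2\rho\,G\leq8\pi k+C(X+H+\eps)^{1+\gamma}+C\delta^\alpha H.
\]
Now use \eqref{eq:H} and $H\les\delta^c$.
\end{proof}

From now on $p$ is the point of Lemma~\ref{lem:decay}. Where $H>0$, define
\[
N=\frac{2\calF}H,\qquad\nu=\frac\theta{H^{1/2}},\qquad d=\frac DH,\qquad W=\nu^2-2Nd+N^2.
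\]
Since $|d|\leq\nu$, both $(\nu-N)^2$ and $(d-N)^2$ are at most $W$. The quantity $W$ measures the failure of self-similarity:
\begin{equation}\label{eq:W}
W=\frac1{\delta H}\int|\delta Z+N(u-p)|^2G.
\end{equation}

\begin{prop}[Frequency estimates]\label{prop:freq}
One of the following holds.
\begin{enumerate}
\item[(A)] The map $u^*$ is constant near $x_0$.
\item[(B)] $H>0$ for large $s$, and there is a real number $m>0$ such that
\[
N\to\frac m2,\qquad\int^\infty W\,ds<\infty,\qquad H\les\delta^m,\qquad\frac{H(s+b)}{H(s)}\to e^{-mb}
\]
as $s\to\infty$, locally uniformly in $b\in\R$.
\end{enumerate}
\end{prop}

\begin{proof}
We will use the following consequence of \eqref{eq:key}, which is trivial when $X\geq1$:
\begin{equation}\label{eq:FX}
\calF\les X+\delta^cH+\eps.
\end{equation}

\textbf{Step 1. The differential inequality.} We claim that on the set $\{H>\eps^{1/2}\}$,
\begin{equation}\label{eq:N}
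N'+\tfrac12W\leq C_1\delta N^2+\omega N,\qquad\text{where}\quad\omega\geq0,\quad\int_s^\infty\omega\les\delta^c.
\end{equation}
By \eqref{eq:H} and \eqref{eq:calF},
\[
N'\leq-2(1-C\delta)\nu^2+2Nd+C\delta N.
\]
If $\nu\geq4N$, the right side is at most $-\nu^2+C\delta N$, and $W\leq2\nu^2$. This gives \eqref{eq:N}.

If $\nu<4N$, then $X<8\calF$. So \eqref{eq:key} and \eqref{eq:FX} give $N-d\leq C(\nu\calF^\gamma+\delta^c)$ and $N\les\nu+\delta^c$. Hence
\[
-2\nu^2+2Nd=-2W+2N(N-d)\leq-2W+C(\nu^2\calF^\gamma+\delta^cN).
\]
Moreover, $\nu^2=N\theta^2/(2\calF)\leq-N\calF'/\calF$ and $\delta\nu^2\leq16\delta N^2$. So \eqref{eq:N} holds with $\omega=C(\delta^c-(\calF^\gamma)')$.

\textbf{Step 2. Propagation.} Fix a small $c_1>0$ and then a large $s_0$. Call $s_1\geq s_0$ \emph{good} if
\[
H(s_1)\geq\eps(s_1)^{1/4}\qquad\text{and}\qquad N(s_1)\leq N_1\coloneqq c_1e^{s_1}.
\]
Suppose that a good $s_1$ exists. Consider an interval $[s_1,s]$ on which $H>\eps^{1/2}$ and $N<2N_1$. By \eqref{eq:N},
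\[
\log\frac{N(s)}{N_1}\leq2C_1c_1+\int_{s_0}^\infty\omega\leq\frac12,\qquad\int_{s_1}^sW\les N_1.
\]
Also $|(\log H)'|\les N_1+W$, because $N_1\geq1$ and $|d-N|\leq W^{1/2}$. Therefore
\[
\log H(s)\geq-\tfrac14c_0e^{s_1}-CN_1(1+s-s_1)\geq-(\tfrac14c_0+Cc_1)e^s\geq-\tfrac13c_0e^s.
\]
Both conditions are strictly improved, so they hold for all $s\geq s_1$.

Now \eqref{eq:N} shows that $W$ is integrable and that $N$ has a limit $m/2$, with $N\geq m/2-C\delta^c$. Since $(\log H)'=-2N+O(W^{1/2}+\delta)$, the limit of $H(s+b)/H(s)$ follows. The bound $H\les\delta^c$ then gives $m>0$. Finally, by \eqref{eq:key},
\[
d\geq N-C(\nu^{1+\gamma}H^\gamma+\delta^c)\geq\frac m2-C(1+W)\delta^c.
\]
Integrating $(\log H)'=-2d+O(\delta)$ gives $H\les\delta^m$. Thus (B) holds.

\textbf{Step 3. The remaining case.} Suppose that no good time exists. Then $H\les\eps^{1/4}+\delta\calF$ for all $s\geq s_0$. At large times where $\calF\geq\eps^{1/8}$ we have $H\les\delta\calF$, and \eqref{eq:FX} gives $\calF\les\theta(\delta\calF)^{1/2}$. At these times $(\log\calF)'\leq-ce^s$.

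Hence, for $c_2>0$ small, $\calF\exp(c_2e^s)$ is nonincreasing wherever it exceeds $1$. It follows that $H\les\exp(-c_2/\delta)$. Consequently
\[
\int_{r^2\leq c_2}|u(t)-p|^2\les\delta e^{c_2/4\delta}H\to0,
\]
and (A) holds.
\end{proof}

\subsection{Tangent maps}

\begin{lem}\label{lem:tangent}
In case \emph{(B)}, the number $m$ is an integer, and \eqref{eq:order}, \eqref{eq:tangent}, and \eqref{eq:size} hold.
\end{lem}

\begin{proof}
Fix an integer $n>m$. By (B), for all large $s$ and $s_*=-\log\delta_*$,
\begin{equation}\label{eq:doubling}
H(s)\les H(s_*)\big(1+(\delta/\delta_*)^n\big),\qquad\delta_*^n\les H(s_*).
\end{equation}

\textbf{Step 1. A bound up to time $T$.} We claim that
\begin{equation}\label{eq:growth}
|u-p|^2\les_aH(s_*)\Big(1+\frac{(r^2+\delta)^n}{\delta_*^n}\Big)\quad\text{on }\calD_a.
\end{equation}
By \eqref{eq:doubling}, only small $r$ matter. There, \eqref{eq:rho} and \eqref{eq:holder} show that $\rho$ is a subsolution of the heat equation on $\calD_{a/4}$.

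Put $\Lambda=5n^2$. If $a^2\delta\leq r^2\leq2\Lambda\delta$, the mean value inequality on a parabolic cylinder of radius $a\sqrt\delta/2$ gives $\rho\les_aH(s)$. Then \eqref{eq:growth} follows from \eqref{eq:doubling}.

On the region $2\Lambda\delta\leq r^2\leq r_1^2$, with $r_1$ small, the function
\[
\Phi=r^{2n}-\Lambda\delta r^{2n-2}
\]
is a supersolution, and $\frac12r^{2n}\leq\Phi\leq r^{2n}$. The inequality $\rho\leq CH(s_*)(1+\delta_*^{-n}\Phi)$ holds on $r^2=2\Lambda\delta$ by the previous case. It holds on $r=r_1$ by \eqref{eq:doubling}. The maximum principle gives \eqref{eq:growth}.

\textbf{Step 2. Compactness.} Let $R_j\to0$ and $s_j=-2\log R_j$. Put
\[
u_j(\sigma,y)=u(T+R_j^2\sigma,\exp_{x_0}(R_jy)),\qquad v_j=H(s_j)^{-1/2}(u_j-p).
\]
With respect to the rescaled metrics, which tend to the Euclidean one,
\[
\partial_\sigma v_j=\Delta v_j+(\na u_j\cdot\na v_j)u_j.
\]
On compact subsets of $(-\infty,0]\times(\R^2\setminus\{0\})$, the maps $v_j$ are bounded by \eqref{eq:growth}. On these sets $u_j\to p$ smoothly, by \eqref{eq:holder} and parabolic regularity. Along a subsequence, $v_j$ therefore converges smoothly there to a solution $v$ of the heat equation. It takes values in $T_p\Sp$, since $v_j\cdot p=-\frac12H(s_j)^{1/2}|v_j|^2$.

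By \eqref{eq:W} and (B), we have $2\sigma v_\sigma+y\cdot\na v=mv$. Hence $v=(-\sigma)^{m/2}V(y/\sqrt{-\sigma})$ for $\sigma<0$, where
\begin{equation}\label{eq:OU}
\Delta V=\tfrac12y\cdot\na V-\tfrac m2V\quad\text{on }\R^2\setminus\{0\}.
\end{equation}

Choose $s_j'$ with $s_j'-s_j\to0$ and $W(s_j')\to0$. Write $H_j=H(s_j')$, and let $w_j(y)$ be the map $u$ at the time $s_j'$, rescaled by the factor $e^{-s_j'/2}$. Then $V_j=H_j^{-1/2}(w_j-p)$ converges smoothly to $V$ away from the origin. At these times $M\les\theta^2+\eps^2\les H_j$. So $V_j$ and $|y||\na V_j|$ are bounded in $L^2(B_1)$. By \eqref{eq:tauZ} and \eqref{eq:W},
\begin{equation}\label{eq:tauj}
H_j^{-1/2}\tau(w_j)=\tfrac12y\cdot\na V_j-\tfrac m2V_j+o(1)\quad\text{in }L^2(B_1).
\end{equation}

\textbf{Step 3. The singularity of $V$ is removable.} By Fatou's lemma, $V$ and the right side $f$ of \eqref{eq:OU} belong to $L^2(B_1)$. The distribution $\Delta V-f$ is supported at the origin and lies in $H^{-2}_{\mathrm{loc}}$. So it is the Dirac mass times a vector $q\in T_p\Sp$.

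Let $\eta_\kappa=\eta(|y|/\kappa)$ with $\kappa$ small. Test the identity
\[
\dv(w_j\times\na w_j)=w_j\times\tau(w_j)
\]
against $\eta_\kappa$, divide by $H_j^{1/2}$, and let $j\to\infty$. By \eqref{eq:tauj}, this gives $|p\times\int\na\eta_\kappa\cdot\na V|\les\kappa$. On the other hand, $-\int\na\eta_\kappa\cdot\na V=q+O(\kappa)$. Thus $q=0$, and $V$ is a smooth solution of \eqref{eq:OU} on $\R^2$.

\textbf{Step 4. The limit is nonzero.} Pair \eqref{eq:tauj} with $\eta_\kappa\,y\cdot\na V_j$. For the left side use \eqref{eq:stress} with $K=1$ and $Y=\eta_\kappa y$. Since $\mathcal S$ is trace-free, only the annulus $\kappa\leq|y|\leq2\kappa$ contributes, up to an error $o(1)$ from the curvature. On the right side, integrate the term containing $m$ by parts. We obtain
\[
\frac12\int\eta_\kappa|y\cdot\na V_j|^2+\frac m2\int\eta_\kappa|V_j|^2\leq C\int_{\kappa\leq|y|\leq2\kappa}\big(|\na V_j|^2+|V_j|^2\big)+o(1).
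\]
Since $V$ is smooth and $m>0$, it follows that $\limsup_j\int_{|y|\leq\kappa}|V_j|^2\les\kappa^2$. By \eqref{eq:growth}, the maps $V_j$ have uniform polynomial growth for $|y|\geq1$. The definition of $H_j$ therefore yields
\[
\int_{\R^2}|V|^2e^{-|y|^2/4}\,dy=1.
\]

Thus $V$ is an eigenfunction of $-\Delta+\frac12y\cdot\na$ with polynomial growth and eigenvalue $m/2$. So $m$ is an integer, and the components of $V$ are Hermite polynomials of degree $m$ or zero. Consequently $v$ is a nonzero homogeneous caloric polynomial. In particular $v(0,\cdot)\neq0$, since $v=e^{\sigma\Delta}v(0,\cdot)$.

We conclude that $h(R_j)/H(s_j)^{1/2}\to\max_{|y|=1}|v(0,y)|>0$, which proves \eqref{eq:tangent}. The sequence $R_j$ was arbitrary, so $h(R)^2$ is comparable to $H(-2\log R)$. Now \eqref{eq:order} follows from (B).

\textbf{Step 5. Proof of \eqref{eq:size}.} Fix a large $s$, and let $R=\sqrt\delta$ and $\zeta=r^2\eta(r/R)^2$. For times in $[s-1,s]$, \eqref{eq:growth} and interior estimates give $E(u;B_{2R}\setminus B_R)\les H(s)\les R^{2m}$. By \eqref{eq:stress} with $K=1$ and $Y=\na\zeta$, at these times
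\[
\frac d{dt}\int\zeta|\na u|^2=-2\int\zeta|u_t|^2+2\int\langle\na^2\zeta,\mathcal S\rangle\leq C\int\zeta|\na u|^2+CR^{2m}.
\]
At some time in $[s-1,s]$ we have $M\les\calF(s-1)\les H(s-1)\les R^{2m}$, and hence $\int\zeta|\na u|^2\les R^{2m+2}$. The interval has length $O(R^2)$ in $t$, so Gronwall's inequality gives \eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:decay}, $u^*$ is continuous on $\Sigma$. By Proposition~\ref{prop:freq} and Lemma~\ref{lem:tangent}, it suffices to show that the open set $U$ of points near which $u^*$ is constant is empty.

Suppose that $U\neq\emptyset$ and $U\neq\Sigma$. Since $\Sigma$ is connected, there is a small geodesic ball $B\subset U$ with a boundary point $x_1\notin U$. Case (B) holds at $x_1$. But $u^*\equiv u^*(x_1)$ on $B$, so the polynomial $P(0,\cdot)$ in \eqref{eq:tangent} vanishes on a half-plane. This is impossible.

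If $U=\Sigma$, then $u^*$ is constant. By Proposition~\ref{prop:ext} the datum is then constant, contrary to the hypothesis.
\end{proof}

\section{Proof of Proposition~\ref{prop:euler}}\label{sec:euler}

By approximation in $H^2$, we may assume that $u$ is smooth and that $u=p$ outside a compact set. The distance to be estimated is at most $4\pi$. It is invariant under dilations, and so is the product $\|\tau(u)\|_{L^2}\|u-p\|_{L^2}$. It therefore suffices to assume
\begin{equation}\label{eq:Theta}
\|\tau(u)\|_{L^2}\leq\Theta,\qquad\|u-p\|_{L^2}\leq\Theta
\end{equation}
with $\Theta$ small in terms of $E_0$, and to bound the distance by $C\Theta^{2+2\gamma}$.

Write $z=x_1+ix_2$ and $\tau=\tau(u)$. Define the density, the Jacobian, and the Hopf differential by
\[
\mathsf e=|\na u|^2,\qquad J=u\cdot(\partial_1u\times\partial_2u),\qquad\varphi=4u_z\cdot u_z.
\]
Since the target is two-dimensional, $\mathsf e^2=|\varphi|^2+4J^2$. Hence
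\begin{equation}\label{eq:defect}
0\leq\mathsf e-2|J|\leq\min\{|\varphi|,|\varphi|^2/\mathsf e\}.
\end{equation}
We have $\partial_{\bar z}\varphi=2u_z\cdot\tau$, and convolution with $|x|^{-1}$ maps $L^1$ to $L^{2,\infty}$. Thus, as in \cite{TopA}, $\|\varphi\|_{L^{2,\infty}}\les\Theta$. Consequently, for $\lambda>0$ and measurable $U$,
\begin{equation}\label{eq:hopf}
|\{|\varphi|>\lambda\}|\les\frac{\Theta^2}{\lambda^2},\qquad\int_U|\varphi|\les\Theta|U|^{1/2},\qquad\int_{|\varphi|>\lambda}|\varphi|\les\frac{\Theta^2}\lambda.
\end{equation}

These bounds alone give an error of order $\Theta^2$. To gain a power, we show that the gradient is rarely small where $u$ is away from $p$. Let $\mathbf D$ denote the covariant derivative on $u^*T\Sp$.

\begin{lem}[Logarithmic Bochner estimate]\label{lem:bochner}
We have $\|\log(1+\mathsf e/4)\|_{\mathrm{BMO}}\les1$. Moreover,
\begin{equation}\label{eq:hess}
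\int_{|\na u|\leq\lambda}|\mathbf D\,du|^2\les\lambda^2\qquad\text{for all }\lambda\geq\Theta.
\end{equation}
\end{lem}

\begin{proof}
Let $\psi=u_z$, so that $|\psi|^2=\mathsf e/4$. Put $A=\mathbf D_z\psi$ and $B=\mathbf D_{\bar z}\psi=\tau/4$. Using the Hermitian product, define
\[
a=\langle A,\psi\rangle,\qquad b=\langle\psi,B\rangle,\qquad w=\lambda^2+|\psi|^2,\qquad f_\lambda=\log(w/\lambda^2).
\]
Then $\partial_zw=a+b$. Commuting $\mathbf D_z$ and $\mathbf D_{\bar z}$ gives
\[
\partial_{\bar z}\partial_zw=|A|^2-|B|^2+2\operatorname{Re}\partial_z\bar b+O(|\psi|^4).
\]
Since $2\operatorname{Re}(\bar b(a+b))-|a+b|^2=|b|^2-|a|^2$, we obtain
\[
\frac14\Delta f_\lambda=\Big(\frac{|A|^2}w-\frac{|a|^2}{w^2}\Big)-\Big(\frac{|B|^2}w-\frac{|b|^2}{w^2}\Big)+2\operatorname{Re}\partial_z\frac{\bar b}w+O(|\psi|^2).
\]
Thus $\Delta f_\lambda=P_\lambda+G_\lambda+\dv F_\lambda$, where all terms have compact support and
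\[
P_\lambda\geq\frac{4\lambda^2|A|^2}{w^2},\qquad|G_\lambda|\les\frac{|\tau|^2}{\lambda^2}+\mathsf e,\qquad|F_\lambda|\les\frac{|\tau|}\lambda.
\]
Integrating over $\R^2$ gives $\int P_\lambda\les1$ for $\lambda\geq\Theta$. This proves \eqref{eq:hess}, because $|\mathbf D\,du|\les|A|+|B|$.

For $\lambda=1$, the function $\Delta f_1$ is the sum of a bounded element of $L^1$ and the divergence of a bounded element of $L^2$. Hence $\|\na f_1\|_{L^{2,\infty}}\les1$. On any square $Q$, the Poincar\'e inequality bounds the mean oscillation of $f_1$ by $C|Q|^{-1/2}\int_Q|\na f_1|\les1$.
\end{proof}

\begin{lem}[Conformality defect]\label{lem:defect}
There is $\beta=\beta(E_0)\in(0,\frac1{200}]$ such that
\[
I\coloneqq\int\rho\,(\mathsf e-2|J|)\les\Theta^{2+\beta}.
\]
\end{lem}

\begin{proof}
Let $\mu=(1+\mathsf e/4)^{1/2}$. For a square $Q$, let $\log\mu_Q$ be the mean of $\log\mu$ over $Q$. By Lemma~\ref{lem:bochner} and the John--Nirenberg inequality \cite{JN}, there is $c_*=c_*(E_0)\in(0,1]$ such that
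\begin{equation}\label{eq:JN}
|\{x\in Q:\mu(x)/\mu_Q\notin(L^{-1},L)\}|\les L^{-c_*}|Q|\qquad\text{for }L\geq1.
\end{equation}
Put $b=c_*/10$, $\beta=c_*^2/200$, and $\kappa=\Theta^\beta$.

\textbf{Step 1.} We show that the set $\mathcal B=\{|u-p|\geq\kappa,\ |\na u|\leq\Theta^{-1/2}\}$ satisfies
\begin{equation}\label{eq:bad}
|\mathcal B|\les\Theta^{2+10\beta}.
\end{equation}
Tile the plane by squares $Q$ of side $\ell=\Theta^{1-2\beta}$.

Suppose first that $\mu_Q\geq\Theta^{b-1}$. Jensen's inequality gives $\mu_Q^2|Q|\leq\int_Q\mu^2$, and hence $|Q|\les\Theta^{2-2b}\int_Q\mathsf e$. On $\mathcal B$ we have $\mu\leq\Theta^{-1/2}$. By \eqref{eq:JN},
\[
|\mathcal B\cap Q|\les\Theta^{c_*(1/2-b)}|Q|\les\Theta^{2+c_*/5}\int_Q\mathsf e.
\]

Suppose next that $\mu_Q<\Theta^{b-1}$. Let $U_Q$ be the subset of $Q$ on which $|\na u|>\kappa^2/\ell=\Theta^{4\beta-1}$. By \eqref{eq:JN}, $|U_Q|\les\Theta^{c_*(b-4\beta)}\ell^2$. By \eqref{eq:Theta}, the mean of $u$ over $Q$ is within $\Theta/\ell=\kappa^2$ of $p$. So for $x\in Q$,
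\[
|u(x)-p|\les\kappa^2+\int_Q\frac{|\na u(y)|}{|x-y|}\,dy\les\kappa^2+\int_{U_Q}\frac{|\na u(y)|}{|x-y|}\,dy.
\]
On $\mathcal B\cap Q$ the last integral is therefore at least $c\kappa$. The weak-type bound for convolution with $|x|^{-1}$ gives
\[
|\mathcal B\cap Q|\les\kappa^{-2}\Big(\int_{U_Q}|\na u|\Big)^2\leq\kappa^{-2}|U_Q|\int_Q\mathsf e\les\Theta^{2+10\beta}\int_Q\mathsf e,
\]
where we used $c_*b=20\beta$. Since $c_*/5\geq10\beta$, summing over all squares proves \eqref{eq:bad}.

\textbf{Step 2.} We estimate $I$ on three regions, using \eqref{eq:defect} and \eqref{eq:hopf}. Since $|\{\rho>\lambda\}|\leq\Theta^2/\lambda$,
\[
\int_{|u-p|<\kappa}\rho|\varphi|\leq\int_0^{\kappa^2}\!\!\int_{\rho>\lambda}|\varphi|\,dx\,d\lambda\les\Theta^2\int_0^{\kappa^2}\lambda^{-1/2}\,d\lambda\les\Theta^{2+\beta}.
\]
By \eqref{eq:bad}, $\int_{\mathcal B}\rho|\varphi|\les\Theta^{2+5\beta}$. On the remaining set, $\mathsf e>\Theta^{-1}$. Its contribution is at most
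\[
\int\rho\min\{|\varphi|,\Theta|\varphi|^2\}\les\Theta^{1/2}\int\rho+\int_{|\varphi|>\Theta^{-1/4}}|\varphi|\les\Theta^{9/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:euler}]
The integral $\int\rho J$ is $4\pi$ times the degree of $u$, because $\int_{\Sp}(1-y\cdot p)\,dA=4\pi$. We have
\begin{equation}\label{eq:split}
\int\rho\,\mathsf e=I+4\int_{J>0}\rho J-2\int\rho J.
\end{equation}
It remains to show that $\int_{J>0}\rho J$ is close to $4\pi\bbZ$.

\textbf{Step 1. Choice of a domain.} Let $\zeta=2J/(\mathsf e+\Theta^2)$, a smooth function with compact support. On $\mathcal T=\{0<\zeta\leq\frac12\}$ we have $\mathsf e\leq2(\mathsf e-2|J|)+\Theta^2$. By Lemma~\ref{lem:defect},
\begin{equation}\label{eq:trans}
\int_{\mathcal T}\rho\,\mathsf e\les\Theta^{2+\beta}.
\end{equation}
Let $\mathcal T'=\{\frac14\leq\zeta\leq\frac12\}$. On this set $|\na u|>\Theta/2$. For $j\geq0$ put $\lambda_j=2^j\Theta$ and $\mathcal T_j=\mathcal T'\cap\{\lambda_j/2<|\na u|\leq\lambda_j\}$. Since $|\na u||\na\zeta|\les|\mathbf D\,du|$, \eqref{eq:hess} gives
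\[
\int_{\mathcal T_j}|u-p||\na u||\na\zeta|\les\lambda_j\Big(\int_{\mathcal T_j}\rho\Big)^{1/2}.
\]
By \eqref{eq:trans}, the right side is $O(\Theta^{1+\beta/2})$. We use this for the $O(|\log\Theta|)$ indices with $\lambda_j\leq\Theta^{-1}$.

If $\lambda_j>\Theta^{-1}$, then $|\varphi|\gtrsim\lambda_j^2$ on $\mathcal T_j$ by \eqref{eq:defect}. So $|\mathcal T_j|\les\Theta^2\lambda_j^{-4}$ by \eqref{eq:hopf}, and the right side is $O(\Theta/\lambda_j)$. These terms sum to $O(\Theta^2)$.

By the coarea formula and Sard's theorem, there is a regular value $\zeta_0\in(\frac14,\frac12)$ such that $\Omega=\{\zeta>\zeta_0\}$ satisfies
\begin{equation}\label{eq:length}
\int_{\partial\Omega}|u-p||\na u|\les\Theta^{1+\beta/2}|\log\Theta|.
\end{equation}
Moreover, $\{J>0\}\setminus\Omega\subset\mathcal T$. By \eqref{eq:trans},
\begin{equation}\label{eq:Omega}
\int_{J>0}\rho J=\int_\Omega\rho J+O(\Theta^{2+\beta}).
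\end{equation}

\textbf{Step 2. Filling in the boundary.} Let $\Gamma$ be a smooth closed curve in $\Sp$ whose weighted length $\mathcal L=\int|\Gamma-p||\dot\Gamma|$ is small. We claim that $\Gamma$ bounds a Lipschitz disk whose area, weighted by $1-y\cdot p$, is $O(\mathcal L^2)$. Let $\Upsilon=\max|\Gamma-p|$.

If $\mathcal L\geq\Upsilon^2/100$, then $\Upsilon$ is small. The geodesic cone over $\Gamma$ with vertex $p$ has area $O(\mathcal L)$, and the weight on it is $O(\Upsilon^2)=O(\mathcal L)$.

If $\mathcal L<\Upsilon^2/100$, then $|\Gamma-p|\geq\Upsilon/2$ everywhere, since otherwise $\mathcal L\geq3\Upsilon^2/8$. So the length of $\Gamma$ is at most $2\mathcal L/\Upsilon\leq\Upsilon/50$. The geodesic cone with vertex on $\Gamma$ has area $O(\mathcal L^2/\Upsilon^2)$, and the weight on it is $O(\Upsilon^2)$. This proves the claim.

Attach such disks to $u|_\Omega$ along the finitely many circles that form $\partial\Omega$. The result is a Lipschitz map from a closed oriented surface to $\Sp$. The integral of the pullback of $(1-y\cdot p)\,dA$ under this map lies in $4\pi\bbZ$. By \eqref{eq:length},
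\[
\dist\Big(\int_\Omega\rho J,\ 4\pi\bbZ\Big)\les\Theta^{2+\beta}|\log\Theta|^2.
\]
Together with \eqref{eq:split}, \eqref{eq:Omega}, and Lemma~\ref{lem:defect}, this proves the proposition with $\gamma=\beta/4$.
\end{proof}

\end{document}
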